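\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{df}{\sc Definition}[section]
\newtheorem{pr}[df]{\sc Proposition}
\newtheorem{thm}[df]{\sc Theorem}
\newtheorem{re}[df]{\sc Remark}
\newtheorem{lem}[df]{\sc Lemma}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\HH{{\bf H}}
\def\rk{{\rm rk}_0}
\def\pf{\noindent{\sc Proof.} }
\def\qed{\hfill$\Box$\medskip}
\begin{document}

\title{Undecidability of circle symmetry\\ for simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\noindent\hfil{Math. Sub. Class.: Primary 57S15, 03D35; Secondary 55N91, 55P62}
\vskip 10pt

No algorithm decides whether a closed simply connected smooth
$8$--manifold admits a nontrivial smooth action of the circle. The
problem is undecidable already for $2$--sphere bundles over one fixed
$6$--manifold. We also prove that computing the rational toral rank is
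equivalent to Hilbert's tenth problem over $\Q$.

\section{Introduction}

Let $M$ be a closed simply connected smooth manifold. A basic problem of
transformation groups is to tell whether the circle acts on $M$
nontrivially; see the introduction of \cite{GR} for a recent mention of
it as open. There are classification results in dimensions $4$ and $5$,
due to Fintushel \cite{Fi} and, for actions without fixed points, to
Koll\'ar \cite{Ko}. In higher dimensions one has obstructions. The
$\widehat A$--genus of a spin manifold is one of them (Atiyah and
Hirzebruch, \cite{AH}). Puppe (\cite{Pu1}, \cite{Pu2}) found another in
the cohomology ring: a $6$--manifold whose cubic form is generic and has
at least six variables carries no circle action.

We show that no computable system of obstructions is complete
(Theorem \ref{main}). The difficulty does not lie in identifying $M$.
By Nabutovsky and Weinberger \cite{NW}, a simply connected manifold of
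dimension at least $5$ can be recognized algorithmically among simply
connected manifolds. Our second subject is the toral rank, the invariant
in Halperin's conjecture \cite{Ha}. Here the closest earlier result is
Amann's theorem \cite{Am} that it is NP-hard to decide whether a given
action is almost free. We prove that the existence of an almost free
action on a rational homotopy type is exactly as hard to decide as the
existence of a rational zero of a polynomial (Theorem \ref{second}).
According to the recent preprint \cite{OA} the latter is undecidable.
Theorem \ref{main} does not depend on that preprint.

The idea of writing quadratic Diophantine equations into cup products
is taken from the work on extension and immersion problems
(\cite{CKMVW}, \cite{Ma}, \cite{MW}). The idea of using a generic cubic
form to suppress symmetry is Puppe's. We need it to suppress symmetry
only in part. A count of parameters in the localization formula shows
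that, in cohomology, every circle action on our sphere bundles looks
like a rotation of the fibres. The two poles of the rotation then give
an integral solution of the equations.

\section{Cubic forms}

\begin{df}\rm A cubic form on $\C^N$ is {\it $k$--short} if it equals
$\sum_{i=1}^k l_im_i^2$ for some complex linear forms $l_i,m_i$.
\end{df}

The forms $l_i,m_i$ may vanish. A scalar multiple of a $k$--short form
is $k$--short.

\begin{lem}\label{generic} If $2kN<\binom{N+2}3$, then there is a
symmetric trilinear form $\mu_0$ on $\Z^N$ with values in $6\Z$ such
that $f(y)=\mu_0(y,y,y)$ is not $k$--short.
\end{lem}

\pf The $k$--short forms are the image of a polynomial map from
$\C^{2kN}$ to the space of cubic forms, which has dimension
$\binom{N+2}3$. So they lie in a proper algebraic subset. The forms
$\mu_0(y,y,y)$ make up a lattice which is Zariski dense. \qed

From now until the end of \S4 we fix quadratic forms with integer
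coefficients
$$Q=(Q_1,\dots,Q_s):\Z^m\rightarrow\Z^s\,.$$
Choose $N$ so large that the number
$$k=4(N+m+s+1)$$
satisfies the inequality of Lemma \ref{generic}, and take $\mu_0$ and
$f$ from that lemma. Set $Y=\Z^N$ and $U=\Z^m$, and let $W$ be free with
basis $w_1,\dots,w_s$. Define a symmetric trilinear form $\mu$ on
$Y\oplus U\oplus W$. On $Y\times Y\times Y$ it is $\mu_0$, and
$$\mu(u,u',w_j)=6\big(Q_j(u+u')-Q_j(u)-Q_j(u')\big)
\qquad{\rm for}\;u,u'\in U\,.$$
All components not obtained from these by symmetry are zero.

We use the existence part of Wall's theorem \cite{Wa}. Let $\mu$ be an
integral symmetric trilinear form and $p$ an integral linear form on a
free abelian group of finite rank, such that
$$\mu(a,a,b)\equiv\mu(a,b,b)\bmod 2\,,\qquad
p(a)\equiv4\mu(a,a,a)\bmod 24\,.$$
Then there is a closed simply connected smooth spin $6$--manifold with
torsion free cohomology and $H^3=0$, whose $H^2$ is the given group,
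whose cup form is $\mu$ and whose first Pontryagin class is $p$.

Our $\mu$ is divisible by $6$, so we may take $p=0$. Denote the
resulting manifold by $B$. For $c\in\Z^s$ let
$$\rho_c\in H^4(B;\Z)={\rm Hom}(Y\oplus U\oplus W,\Z)$$
be the class which vanishes on $Y\oplus U$ and sends $w_j$ to $12c_j$.

\begin{lem}\label{square} If $u\in U$ and $Q(u)=c$, then $u^2=\rho_c$.
If $\beta\in H^2(B;\Z)$ and $\beta^2=\rho_c$, then the $U$--component
$u$ of $\beta$ satisfies $Q(u)=c$.
\end{lem}

\pf The form $\mu(u,u,\cdot)$ vanishes on $Y\oplus U$. For any $\beta$
with $U$--component $u$ we have
$\mu(\beta,\beta,w_j)=\mu(u,u,w_j)=12Q_j(u)$. \qed

\section{Localization}

For $c\in\Z^s$ consider the graded ring
$$R_c=H^*(B;\Z)[x]/(x^2-\rho_c)\,,\qquad\deg x=2\,.$$
It is torsion free, concentrated in even degrees, and of rank $k$.

\begin{pr}\label{nec} Let $c\neq0$ and let $M$ be a closed smooth
manifold with $H^*(M;\Z)\simeq R_c$. If $M$ admits a nontrivial smooth
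circle action, then $Q(u)=c$ has a solution in $\Z^m$.
\end{pr}

\pf The manifold $M$ is connected, orientable and $8$--dimensional.
Orient it so that $\int_Mx\,\omega=\int_B\omega$ for $\omega\in H^6(B)$.
After dividing the circle $T$ by the kernel of the action we may assume
that the action is effective.

Let $F$ run through the components of the fixed set. They are closed
submanifolds of dimension $0$, $2$, $4$ or $6$, and
$$\sum_F\dim H^*(F;\Q)\leq\dim H^*(M;\Q)=k\,,\eqno(1)$$
see \cite{AP}. Give the normal bundle $\nu_F$ the complex structure for
which all weights are positive, and orient $F$ accordingly. The
representation of $T$ on a fibre of $\nu_F$ is faithful. Hence for
$\dim F=6$ its only weight is $1$. In this case write the Poincar\'e
dual of $F$ as
$$\tau_F=n_Fx+b_F\,,\qquad n_F\in\Z,\quad b_F\in H^2(B;\Z)\,.$$
Products of four classes from $H^2(B)$ vanish, so
$$\int_Fy^3=\int_M\tau_F\,y^3=n_Ff(y)\qquad{\rm for}\;y\in Y\,.\eqno(2)$$

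Let $H^*(BT;\Z)=\Z[t]$. The odd cohomology of $M$ is zero, so
$H^2_T(M;\Z)\rightarrow H^2(M;\Z)$ is onto. Choose a linear section
$a\mapsto\widetilde a$. Then
$$\widetilde a_{|F}=a_{|F}+\ell_F(a)\,t\,,$$
where $\ell_F:H^2(M;\Z)\rightarrow\Z$ is linear.

Let $\eta$ be either $1$ or $\widetilde x$. We apply the localization
formula (\cite{AB}, \cite{BV}) to $\eta\,\widetilde y^3$ and put $t=1$:
$$\int_M\eta\,\widetilde y^3=
\sum_F\int_F\kappa_F\,\big(y_{|F}+\ell_F(y)\big)^3\,,\qquad
\kappa_F=\frac{\eta_{|F}}{e_T(\nu_F)}\Big|_{t=1}\in H^*(F;\Q)\,.$$
The summand corresponding to $F$ equals
$\int_F\kappa_Fy^3+\ell_F(y)\,q_F(y)$, where
$$q_F(y)=3\int_F\kappa_Fy^2+3\ell_F(y)\int_F\kappa_Fy
+\ell_F(y)^2\int_F\kappa_F\,.$$
The quadratic form $q_F$ depends only on
$(y_{|F},\ell_F(y))\in H^2(F;\Q)\oplus\Q$. Thus over $\C$ it is a sum of
at most $\dim H^*(F;\Q)$ squares of linear forms. By (1) the cubic form
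$\sum_F\ell_Fq_F$ is $k$--short.

The term $\int_F\kappa_Fy^3$ vanishes if $\dim F<6$. If $\dim F=6$, only
the component of $\kappa_F$ of degree zero contributes to it. As the
normal weight is $1$, this component is $1$ for $\eta=1$ and $\ell_F(x)$
for $\eta=\widetilde x$. On the left-hand side of the formula we have
$\int_M\widetilde y^3=0$ and $\int_M\widetilde x\,\widetilde y^3=f(y)$,
by degrees. Using (2) we see that the two forms
$$\Big(\sum_{\dim F=6}n_F\Big)f\qquad{\rm and}\qquad
\Big(1-\sum_{\dim F=6}\ell_F(x)\,n_F\Big)f$$
are $k$--short. Since $f$ is not, we obtain
$$\sum_{\dim F=6}n_F=0\,,\qquad\sum_{\dim F=6}\ell_F(x)\,n_F=1\,.
\eqno(3)$$

Call a $6$--dimensional component $F$ a {\it pole} if $n_F\neq0$, and for
a pole put $\beta_F=b_F/n_F\in H^2(B;\Q)$. By (3) there are at least two
poles. Distinct poles $F,F'$ are disjoint, so $\tau_F\tau_{F'}=0$, that
is
$$0=(x+\beta_F)(x+\beta_{F'})
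=x(\beta_F+\beta_{F'})+(\rho_c+\beta_F\beta_{F'})\,.$$
Therefore
$$\beta_{F'}=-\beta_F\,,\qquad\beta_F^2=\rho_c\,.$$
Three poles would give $\beta_F=0$, which contradicts $\rho_c\neq0$. So
there are exactly two, $F$ and $F'$. Now (3) says that $n_{F'}=-n_F$ and
$$n_F\big(\ell_F(x)-\ell_{F'}(x)\big)=1\,.$$
Both factors are integers. Hence $n_F=\pm1$ and the class $\beta_F$ is
integral. Lemma \ref{square} gives the solution. \qed

\section{Sphere bundles}

Let $E$ be the tautological bundle over $S^4=\HH P^1$, regarded as a
complex bundle of rank two. Its projectivization is the fibration
$\pi:\C P^3\rightarrow S^4$. The class $\sigma=-c_2(E)$ generates
$H^4(S^4;\Z)$. We will pull $\pi$ back to $B$. Some care is needed, since
an $SU(2)$--bundle over a $6$--manifold need not be determined by $c_2$,
see \cite{AR}.

For a finite complex $X$ of dimension at most $6$ the set
$\pi^4(X)=[X,S^4]$ coincides with the stable cohomotopy group. It is an
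abelian group, natural in $X$, and $\varphi\mapsto\varphi^*\sigma$ is a
homomorphism
$$\pi^4(X)\rightarrow H^4(X;\Z)\,.$$
For $\dim X\leq4$ this is an isomorphism. For $X=B$ we have
$H^5(B;\Z/2)=0$, and the first two stable stems are $\Z/2$. So by the
Atiyah--Hirzebruch spectral sequence the kernel has order at most $2$ and
the image contains $2H^4(B;\Z)$. Thus we can choose classes
$\varphi_c\in\pi^4(B)$, additive in $c\in\Z^s$, with
$\varphi_c^*\sigma=\rho_c$.

\begin{df}\rm The manifold $M_c$ is the pull-back of
$\pi:\C P^3\rightarrow S^4$ by a smooth map $B\rightarrow S^4$
representing $4\varphi_c$.
\end{df}

It is a closed simply connected $8$--manifold, well defined up to
diffeomorphism. The projective bundle formula gives
$$H^*(M_c;\Z)\simeq R_{4c}\,.\eqno(4)$$

\begin{pr}\label{suf} If $Q(u)=c$ has a solution in $\Z^m$, then $M_c$
admits a nontrivial smooth circle action.
\end{pr}

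\pf A basis of $U$ defines a map $g:B\rightarrow K=(\C P^\infty)^m$. We
first deform $g$ into the $4$--skeleton $K'$ of $K$. Up to homotopy $B$
is a $4$--complex with one $6$--cell attached, and we may assume that $g$
is cellular. The pair $(K,K')$ is $5$--connected and $K'$ is simply
connected, so
$$\pi_6(K,K')=H_6(K,K';\Z)=H_6(K;\Z)\,.$$
The top cell of $B$ represents $g_*[B]$ in this group. That class is zero
because $\mu$ vanishes on $U\times U\times U$. Hence we may assume that
$g$ maps $B$ to $K'$.

Write the solution as $u=g^*\widehat u$ with $\widehat u\in H^2(K';\Z)$.
Let $L$ be the line bundle over $K'$ with $c_1(L)=2\widehat u$, and let
$\gamma\in\pi^4(K')$ correspond to $\widehat u^2$. The classifying map of
the $SU(2)$--bundle $L\oplus L^{-1}$ can be deformed into $S^4$. It
represents $4\gamma$, since $-c_2(L\oplus L^{-1})=4\widehat u^2$.

By Lemma \ref{square} the classes $g^*\gamma$ and $\varphi_c$ have the
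same image in $H^4(B;\Z)$. Their difference has order at most $2$, so
$4g^*\gamma=4\varphi_c$. Therefore $M_c$ is diffeomorphic to the
projectivization of $g^*L\oplus g^*L^{-1}$. The circle acts on it through
scalar multiplication on the first summand. \qed

\section{Example -- sums of two squares}

Take $s=1$ and $Q(u_1,u_2)=u_1^2+u_2^2$. If $u_1^2+u_2^2=4n$, then $u_1$
and $u_2$ are even. So by (4) and Propositions \ref{nec} and \ref{suf},
for $n\geq1$ the manifold $M_n$ has a nontrivial smooth circle action
exactly when $n$ is a sum of two squares. The circle acts on $M_1$,
$M_2$, $M_4$ and $M_5$, and does not act on $M_3$, $M_6$ or $M_7$.

The integral structure matters. For $Q=(u_1^2,\,u_1u_2)$ the manifold
$M_{(81,9)}$ has an action, given by $u=(9,1)$. The manifold $M_{(9,1)}$
has none, because $Q(u)=(36,4)$ has no integral solution. Their rational
cohomology rings are isomorphic, by a rescaling of $x$.

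\section{Toral rank}

In this section coefficients are rational. Let $X$ be a simply connected
space with finite dimensional cohomology. Its toral rank $\rk(X)$ is the
largest $r$ such that an $r$--dimensional torus acts with finite
stabilizers on a finite complex of the rational homotopy type of $X$. Let
$(\Lambda V,d)$ be the minimal model of $X$.

\begin{pr}\label{halp}{\rm \cite{Ha}, \cite[Prop.~7.17]{FOT}}. We have
$\rk(X)\geq r$ if and only if the algebra
$\Q[t_1,\dots,t_r]\otimes\Lambda V$, $\deg t_i=2$, has a differential $D$
with finite dimensional cohomology, such that $Dt_i=0$ and $D\equiv d$
modulo $(t_1,\dots,t_r)$.
\end{pr}

For the ``if'' part one may use any connected commutative model of $X$ in
place of $\Lambda V$, and then pass to the relative minimal model over
$\Q[t_1,\dots,t_r]$. Suppose $H^j(X)=0$ for $j>n$. The Gysin sequence,
applied $r$ times, shows that the cohomology of $D$ vanishes above degree
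$n-r$.

Let $b:\Q^m\times\Q^m\rightarrow\Q^s$ be a bilinear map and let
$c\in\Q^s$. Form the graded commutative algebra
$$P=\Q\oplus P^4\oplus P^7\oplus P^{11}\,,\qquad
P^4=P^7=\Q^m,\quad P^{11}=\Q^s\,,$$
in which the product $P^4\times P^7\rightarrow P^{11}$ is $b$. Put
$$H=\big(P\otimes\Lambda(y,z)\big)\times_\Q\Q[a]/(a^9)\,,\qquad
\deg y=5,\quad\deg z=13,\quad\deg a=4\,.$$
This is the fibre product over the augmentations, so $a$ annihilates $y$,
$z$ and the positive part of $P$. Let $\psi$ be the derivation of $H$ of
degree $-2$ which sends $z$ to $c\in P^{11}$ and vanishes on $P$, $y$ and
$a$. Define
$$A_{b,c}=\Lambda(v)\otimes H\,,\qquad\deg v=3,\quad dv=0,\quad
dh=-v\,\psi(h)\;\;{\rm for}\;h\in H\,.$$
It is a finite dimensional model of a simply connected space $X_{b,c}$.

\begin{pr}\label{rank} We have $\rk(X_{b,c})\geq1$ if and only if
$b(\beta,\beta')=c$ for some $\beta,\beta'\in\Q^m$.
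\end{pr}

\pf Given a solution $\beta\in P^4$, $\beta'\in P^7$, define a derivation
$\theta$ of $H$ of degree $-1$ by
$$\theta(y)=\beta\,,\qquad\theta(z)=y\beta'\,,\qquad
\theta(P)=0\,,\qquad\theta(a)=0\,.$$
Then $\theta^2=\psi$. On $\Q[t]\otimes A_{b,c}$ set $Dv=t^2$ and
$Dh=t\,\theta(h)-v\,\psi(h)$. We have
$$D^2h=t^2(\theta^2-\psi)h+tv(\theta\psi-\psi\theta)h=0\,.$$
The cohomology is a finitely generated $\Q[t]$--module killed by $t^2$.
Hence $\rk\geq1$.

Conversely, let $C=(\Q[t]\otimes\Lambda V,D)$ be as in Proposition
\ref{halp}. The space $X=X_{b,c}$ has $H^2(X)=0$ and $H^3(X)=\Q v$. Its
top cohomology lies in degree $35$ and is spanned by $va^8$. Thus
$H^{35}(C)=0$, and $V=\Q v'\oplus Z$ with $\deg v'=3$ and $Z$ in degrees
at least $4$. By degrees $Dv'=\varepsilon t^2$ for some
$\varepsilon\in\Q$.

We claim that $\varepsilon\neq0$. Let $a'\in V^4$ represent $a$. Then
$Da'=\delta\,tv'$ with $\delta\in\Q$. The coefficient of $t$ in $D$
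induces a derivation of $H^*(X)$. Applied to the relation $a^9=0$ it
gives $9\delta\,[v']a^8=0$, so $\delta=0$. If also $\varepsilon=0$, then
$v'(a')^8$ is a cocycle of $C$ with nonzero image in $H^{35}(X)$. This is
impossible, and the claim follows. Rescale $v'$ so that $Dv'=t^2$.

On $\Lambda Z$ write
$$D=d_0+t\,\theta+t^2\theta_2+v'\psi'+
({\rm terms\;divisible\;by}\;t^3\;{\rm or}\;tv')\,,$$
where $d_0,\theta,\theta_2,\psi'$ are derivations of $\Lambda Z$. The
equation $D^2=0$ shows that $d_0$ is a differential, that $\theta$ and
$\psi'$ commute with $d_0$ in the graded sense, and that
$$\theta^2+[d_0,\theta_2]+\psi'=0\,.\eqno(5)$$
A quasi-isomorphism $\Lambda V\rightarrow A_{b,c}$ sends $v'$ to
$\lambda v$ with $\lambda\neq0$. It induces a map between the long exact
sequences of the ideals $(v')$ and $(v)$. By the five lemma and induction
on the degree, the resulting ring map $H^*(\Lambda Z,d_0)\rightarrow H$
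is an isomorphism. Comparing the connecting homomorphisms we see that it
carries $\lambda\psi'$ to $-\psi$. So by (5), $\theta$ induces a
derivation of $H$ of degree $-1$ with
$$\lambda\theta^2=\psi\,.$$

Now $H^{12}=yP^7\oplus\Q a^3$, $H^4=P^4\oplus\Q a$ and $H^3=H^6=0$. Hence
$\theta$ vanishes on $a$ and on $P^7$, and
$$\theta(z)\in y\beta'+\Q a^3\,,\qquad\theta(y)\in\beta+\Q a$$
for some $\beta\in P^4$, $\beta'\in P^7$. Since $a\beta'=0$, we get
$c=\lambda\theta^2(z)=b(\lambda\beta,\beta')$. \qed

In the other direction, the condition of Proposition \ref{halp} involves
only finitely many unknowns.

\begin{lem}\label{finite} Suppose $H^j(X)=0$ for $j>n$, and let
$1\leq r\leq n$. Then $\rk(X)\geq r$ if and only if
$C=\Q[t_1,\dots,t_r]\otimes\Lambda V^{\leq n+2}$ has a differential $D$
such that $Dt_i=0$, $D\equiv d$ modulo $(t_1,\dots,t_r)$, and $H^j(C)=0$
for $n-r<j\leq n+1$.
\end{lem}

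\pf If $\rk(X)\geq r$, take $D$ from Proposition \ref{halp}. It preserves
$C$, because $d$ is decomposable. The subalgebra $C$ contains all
elements of degree at most $n+2$, so its cohomology in degrees at most
$n+1$ is that of the whole algebra.

Conversely, let $I\subset C$ be the sum of $C^{>n-r}$ and of a complement
to the cocycles in $C^{n-r}$. This is a differential ideal with
$H^j(I)=0$ for $j\leq n+1$. Adjoin an exterior algebra
$\Lambda=\Lambda(s_1,\dots,s_r)$ with $Ds_i=t_i$. Filtering by word
length in the $s_i$ we get $H^j(I\otimes\Lambda)=0$ for $j\leq n+1$.
Therefore
$$C\otimes\Lambda\rightarrow(C/I)\otimes\Lambda$$
is an isomorphism on cohomology in degrees at most $n$. The projection
$C\otimes\Lambda\rightarrow\Lambda V^{\leq n+2}$ is a surjective
quasi-isomorphism onto a Sullivan algebra, so it has a section. The
algebra $(C/I)\otimes\Lambda$ is zero above degree $n$. Hence the
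composite $\Lambda V^{\leq n+2}\rightarrow(C/I)\otimes\Lambda$ extends by
zero to a quasi-isomorphism from $\Lambda V$.

Thus $(C/I)\otimes\Lambda$ is a model of $X$. Adjoin new cocycles $t_i'$
of degree $2$ and change the differential to $Ds_i=t_i-t_i'$. The result
is quasi-isomorphic to the finite dimensional algebra $C/I$, so
$\rk(X)\geq r$. \qed

\section{Undecidability}

As an input of an algorithm, a manifold is a compact smooth semialgebraic
submanifold of a Euclidean space, given by a formula with rational
coefficients. A rational homotopy type is given by the structure
constants of a finite dimensional commutative differential graded algebra
$A$ over $\Q$ with $A^0=\Q$ and $A^1=0$.

We use the theorem of Davis, Putnam, Robinson and Matiyasevich
\cite{Mat}. For every recursively enumerable set $S$ of positive integers
there is a polynomial $p$ over $\Z$ such that a positive integer $n$ lies
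in $S$ if and only if $p(n,u_2,\dots,u_e)=0$ is solvable in integers.

\begin{thm}[Circle actions]\label{main} Let $S$ be a recursively
enumerable set of positive integers. There is a computable sequence of
closed simply connected smooth $8$--manifolds $M(n)$, all of them
$2$--sphere bundles over the same base, with the following properties:
\begin{itemize}
\item if $n\in S$, then $M(n)$ admits a nontrivial smooth circle action,
\item if $n\notin S$, then no closed smooth manifold with the integral
cohomology ring of $M(n)$ admits one.
\end{itemize}
In particular, no algorithm decides whether a closed simply connected
smooth $8$--manifold admits a nontrivial smooth circle action.
\end{thm}

\pf Introduce new unknowns for the monomials of $p$ and for their
divisors. This gives a system of equations of degree at most $2$ over
$\Z$, in unknowns $u_1,\dots,u_l$, which has an integral solution with
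$u_1=n$ exactly when $n\in S$. Add unknowns $u_{l+i}$ and equations
$u_{l+i}=u_i^2$ for $1\leq i\leq l$. Homogenize all the equations to
degree $2$ with one more unknown $u_0$, and call the resulting forms
$Q_3,\dots,Q_s$. Put
$$Q_1=u_0^2\,,\qquad Q_2=u_0u_1\,,\qquad c(n)=(1,n,0,\dots,0)\,,\qquad
M(n)=M_{c(n)}\,.$$

If $n\in S$, then $Q(u)=c(n)$ has a solution with $u_0=1$, and
Proposition \ref{suf} gives an action. Suppose now that the circle acts
nontrivially on a closed manifold with the cohomology ring of $M(n)$. By
(4) and Proposition \ref{nec} the system $Q(u)=4c(n)$ has an integral
solution. Changing its sign if necessary, we have $u_0=2$ and $u_1=2n$.
The equations $2u_{l+i}=u_i^2$ show that $u_1,\dots,u_l$ are even. Their
halves solve the original system, so $n\in S$.

It remains to produce a formula for $M(n)$. The manifold $B$ is stably
parallelizable, since the only obstructions are $w_2$ and $p_1/2$. So it
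has a tubular neighbourhood $B\times D$ in a Euclidean space, with $D$ a
disc. Approximate the projection to $D$, in the $C^1$ sense, by a
polynomial map with rational coefficients. One component of its zero set
is diffeomorphic to $B$, and this component is semialgebraic over $\Q$.
We take it as our model of $B$.

Identify $S^4$ with $\HH\cup\{\infty\}$. Choose smooth maps
$h',h'':B\rightarrow S^4$ representing $4\varphi_{(1,0,\dots,0)}$ and
$4\varphi_{(0,1,0,\dots,0)}$. Since $\dim B<8$, we may assume that
$(h',h'')$ takes values in
$$\Omega=(S^4\times S^4)\setminus\{(0,\infty),(\infty,0)\}\,.$$
After another approximation both maps have the form $G/|G|$, where $G$ is
a polynomial map to $\R^5$ with rational coefficients. None of these data
depends on $n$.

Quaternionic multiplication $(q',q'')\mapsto q'(q'')^n$ defines a smooth
map $\Omega\rightarrow S^4$. Indeed, at each point of $\Omega$ both
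coordinates are finite or both are nonzero, and in the second case the
inverse of the product is $(q'')^{-n}(q')^{-1}$. On the wedge
$S^4\times\{1\}\cup\{1\}\times S^4$ this map has degrees $1$ and $n$. The
inclusions of the wedge and of $\Omega$ in $S^4\times S^4$ are
$7$--connected, so $(h',h'')$ can be deformed into the wedge inside
$\Omega$. It follows that $h'(h'')^n$ represents
$[h']+n[h'']=4\varphi_{c(n)}$. Therefore
$$M(n)=\{(\xi,\zeta)\in B\times\C P^3:\;
\pi(\zeta)=h'(\xi)\,h''(\xi)^n\}\,,$$
where $\C P^3$ is embedded as the set of Hermitian projections of rank
one. This formula is computable from $n$. For the last assertion take a
set $S$ which is not recursive. \qed

\begin{thm}[Toral rank]\label{second} Each of the following problems
reduces effectively to the other:
\begin{itemize}
\item given a simply connected rational homotopy type $X$ with finite
dimensional cohomology and a number $r\geq1$, decide whether
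$\rk(X)\geq r$,
\item given a polynomial over $\Z$ in any number of variables, decide
whether it has a rational zero.
\end{itemize}
The second problem reduces already to the case $r=1$ of the first.
\end{thm}

\pf The minimal model of $X$ is computable in any finite range of
degrees. Let $n$ be the top degree of $H^*(X)$. If $r>n$ the answer is
negative. Otherwise Lemma \ref{finite} expresses $\rk(X)\geq r$ as the
solvability over $\Q$ of finitely many polynomial equations and rank
conditions in the coefficients of $D$. These can be merged into a single
equation. One replaces $g\neq0$ by $gw=1$ with a new unknown $w$, a
disjunction by a product, and a conjunction by a sum of squares.

Conversely, replace a polynomial equation by a system of equations of
degree at most $2$ in unknowns $u_1,\dots,u_l$. With $u_0=1$ each of them
reads $\sum_{i,j\geq0}e_{ij}u_iu_j=0$. Consider the bilinear system
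$$\beta_0\beta_0'=1\,,\qquad\beta_i\beta_0'-\beta_0\beta_i'=0\,,\qquad
\sum_{i,j\geq0}e_{ij}\beta_i\beta_j'=0\,.$$
A solution $u$ gives the solution $\beta=\beta'=u$. A solution
$(\beta,\beta')$ gives the solution $u_i=\beta_i\beta_0'$, because then
$u_iu_j=\beta_i\beta_j'$. Now apply Proposition \ref{rank}. \qed

\begin{re}\rm The main theorem of the preprint \cite{OA} states that the
second problem of Theorem \ref{second} is undecidable. Granting it, the
toral rank is not computable, and one cannot even decide whether it
vanishes.
\end{re}

\begin{re}\rm A compact Lie group of positive dimension contains a
circle. So by Theorem \ref{main} the smooth degree of symmetry of simply
connected $8$--manifolds is not computable. Moreover, if $S$ is not
recursive, its complement is not recursively enumerable. Hence for every
sound, recursively axiomatized extension of set theory some $M(n)$ has no
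nontrivial smooth circle action, although the theory does not prove it.
Our argument concerns smooth actions in dimension $8$. It leaves the
dimensions $6$ and $7$ open.
\end{re}

\end{document}
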